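\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Finite groups of units and non-split extensions]{Finite groups of units in integral group rings and non-split extensions}
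\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite group $U$ which is not abelian-by-nilpotent embeds in the normalized unit group of the integral group ring of some finite group $G$ having no subgroup isomorphic to $U$. Thus the Subgroup Isomorphism Problem has a negative answer for all non-solvable groups, and already for groups of order $24$. The units come from non-split extensions $G\to U$ for which $\ZZ G\to\ZZ U$ splits. In the opposite direction we prove that if the Sylow $p$-subgroups of $G$ are abelian, then every finite $p$-group of normalized units of $\ZZ G$ is isomorphic to a subgroup of $G$. The proofs use graphs of groups, relatively projective lattices and group cohomology.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a finite group and let $\V(\ZZ G)$ be the group of \emph{normalized} units of its integral group ring, i.e.\ of the units whose coefficients add up to $1$. Since Higman's thesis \cite{Hig40} a guiding theme in the study of $\ZZ G$ has been that the finite subgroups of $\V(\ZZ G)$ should resemble the subgroups of $G$, see \cite{Seh93, MdR19}. If $G$ is nilpotent, then each of them is \emph{rationally conjugate}, that is conjugate in $\QQ G$, to a subgroup of $G$ \cite{Wei91}. In general this fails even for cyclic subgroups \cite{EM18}, and so one compares isomorphism types instead. For cyclic groups this is the Spectrum Problem, and for cyclic groups of order $pq$ it is the Prime Graph Question, which Caicedo and Margolis \cite{CM21} answered when a Sylow $p$-subgroup of $G$ has order $p$. Both are special cases of the following problem of Kimmerle, cf.\ \cite{Mar17}.

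\begin{quote}\textbf{Subgroup Isomorphism Problem:} For which finite groups $U$ is it true that every finite group $G$ such that $U$ embeds in $\V(\ZZ G)$ has a subgroup isomorphic to $U$?\end{quote}

We say that (SIP) \emph{holds} for such a group $U$. Recall that a finite group is \emph{elementary} if it is the direct product of a cyclic group and a group of prime power order. Our main result says that any finite group can be placed in $\V(\ZZ G)$, while all subgroups of $G$ up to a prescribed order are abelian-by-elementary.

\begin{theorem}\label{main}
Let $U$ be a finite group and $n$ a positive integer. Then there are a finite group $G$ and an epimorphism $\pi:G\to U$ with the following properties.
\begin{enumerate}
\item[(a)] There is a ring homomorphism $s:\ZZ U\to\ZZ G$ which is right inverse to the map $\ZZ G\to\ZZ U$ induced by $\pi$. In particular $s(U)$ is a subgroup of $\V(\ZZ G)$ isomorphic to $U$.
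\item[(b)] If $J\le G$ has order at most $n$, then $J\cap\ker\pi$ is abelian and $\pi(J)$ is elementary.
\item[(c)] Every elementary subgroup of $s(U)$ is rationally conjugate to a subgroup of $G$.
\end{enumerate}
\end{theorem}

It is known that (SIP) holds for cyclic groups of prime power order \cite{CL65}, for $C_p\times C_p$ by work of Kimmerle and Hertweck \cite{Her08} and for $C_4\times C_2$ \cite{Mar17}. For solvable $G$ the statement has recently been proved when $U$ is a Frobenius group $C_p\rtimes C_{q^k}$ \cite{PRV25}, see also \cite{Ver26}. The negative answers recorded in \cite{Mar17, MdR19} all stem from Hertweck's counterexample to the Isomorphism Problem \cite{Her01}, which has order $2^{21}\cdot 97^{28}$. Theorem~\ref{main} decides the problem for all groups outside a narrow class.

\begin{corollary}\label{SIP}
If \textup{(SIP)} holds for $U$, then $U$ has an abelian normal subgroup with elementary quotient. In particular \textup{(SIP)} fails for every group which is not abelian-by-nilpotent, such as every non-solvable group, $S_4$ and $\SL(2,3)$. It also fails for some nilpotent groups of class $2$.
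\end{corollary}

\begin{corollary}\label{nonsplit}
Every finite group $U$ which is not elementary has a finite non-split extension $G\to U$ such that the ring homomorphism $\ZZ G\to\ZZ U$ splits.
\end{corollary}

By Theorem~\ref{main}(c) these counterexamples cannot be detected on cyclic subgroups or on $p$-subgroups of $s(U)$. The assertion that the finite $p$-subgroups of $\V(\ZZ G)$ are isomorphic to subgroups of $G$ is known as the weak Sylow like theorem for $G$, see \cite{KM17}. Our second result establishes it whenever the Sylow $p$-subgroups are abelian.

\begin{theorem}\label{sylow}
Let $G$ be a finite group with an abelian Sylow $p$-subgroup $P$. Then every finite $p$-subgroup of $\V(\ZZ G)$ is isomorphic to a subgroup of $P$.
\end{theorem}

This was known for cyclic $P$ \cite{Her08} and for $p=2$ \cite{Kim15}. If $P$ has order $p$, even rational conjugacy was obtained in \cite{EM22} by developing the method of \cite{CM21}. For $\PSL(2,p^f)$ the question was raised by Hertweck, H\"ofert and Kimmerle \cite{HHK09} and answered for $f=3$ in \cite{BM15}. We can now answer it for all $f$.

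\begin{corollary}\label{psl}
Let $G=\PSL(2,q)$ for any prime power $q$. Then every subgroup of $\V(\ZZ G)$ of prime power order is isomorphic to a subgroup of $G$.
\end{corollary}

The proof of Theorem~\ref{main} follows the general plan of Eisele and Margolis \cite{EM18}, which builds on \cite{CW00}: one prescribes the character of a bimodule, realizes it $p$-adically for every $p$ and uses a big centralizer to remove the global obstruction. The groups and the $p$-adic step are different. We take an extension of $U$ which splits, compatibly with conjugation, over the elementary subgroups and over no others. By Brauer's induction theorem it has a virtual character which would be the permutation character on the cosets of a complement, if there were one. We then enlarge the kernel until almost all simple modules are close to being free over the lifted subgroups. This provides enough projective summands to absorb the negative part of the virtual character. Theorem~\ref{sylow} is proved independently. Its proof replaces the Brauer trees of \cite{CM21, EM22} by a decomposition of the bimodule in the spirit of Carlson's connectedness theorem \cite{Car84}, and by a determinant for stable automorphisms. Neither proof uses the classification of finite simple groups.

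Section~\ref{prelim} collects the known facts we need. In Section~\ref{prep} we construct the extensions and study their modules, and in Section~\ref{proofs} we prove Theorem~\ref{main}. Section~\ref{abelian} contains the proof of Theorem~\ref{sylow}. The corollaries are derived in Section~\ref{appl}.

\section{Preliminaries and Notation}\label{prelim}
We write $x^h=h^{-1}xh$, and $g_p$ denotes the $p$-part of a group element $g$. The $p$-adic integers and numbers are denoted by $\ZZ_p$ and $\QQ_p$. Modules are finitely generated left modules, $\chi_X$ is the character of a lattice $X$ and $\bar X=X/pX$. For a normal subgroup $N$ we write $X_N$ for the \emph{coinvariants}, i.e.\ the largest quotient of $X$ on which $N$ acts trivially. If $F$ is a field of characteristic $0$, then $R_F(G)$ is the ring spanned by the characters of $FG$-modules.

\subsection{Units in integral group rings}
Let $R$ be one of $\ZZ_p$, $\QQ_p$, $\QQ$. A homomorphism $s:U\to(RG)^\times$ turns $RG$ into an $R[G\times U]$-module $RG_s$ via $(g,u)\cdot m=g\,m\,s(u)^{-1}$. Every $R[G\times U]$-module which is free of rank one over $RG$ is of this form, and $RG_s\cong RG_{s'}$ if and only if $s$ and $s'$ are conjugate under $(RG)^\times$. The character of $RG_s$ is
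\begin{equation}\label{double}
(g,u)\mapsto |C_G(g)|\,\varepsilon_g(s(u)),
\end{equation}
where the \emph{partial augmentation} $\varepsilon_g$ adds up the coefficients of the conjugates of $g$. These facts and part (1) of the next lemma can be found in \cite[Section 2]{MdR19}. Part (2) is the usual $p$-power congruence modulo commutators, cf.\ \cite{CL65}.

\begin{lemma}\label{pa}
Let $v\in\V(\ZZ G)$ and $g\in G$.
\begin{enumerate}
\item If $v$ has prime order $p$ and $\varepsilon_g(v)\ne0$, then $g$ has order $p$.
\item If $q$ is a power of $p$ and $\varepsilon_g(v^q)\not\equiv 0\bmod p$, then $g$ is a $q$-th power in $G$.
\end{enumerate}
\end{lemma}

\subsection{Lattices and algebras}
We freely use Brauer's induction theorem and his characterization of characters. For $\ZZ_pG$-lattices we use the Krull--Schmidt theorem, Fitting's lemma and relative projectivity. Idempotents and units lift along epimorphisms of finite $\ZZ_p$-algebras, and projective lattices are determined by their characters. For these results and the following standard facts we refer to \cite{Ben91, Ser77}. Part (2) is a consequence of Lang's theorem.

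\begin{lemma}\label{facts}
Let $G$ be a finite group.
\begin{enumerate}
\item Let $\mathcal O$ be a finite unramified extension of $\ZZ_p$. Reduction modulo $p$ is a bijection between the isomorphism classes of direct summands of a permutation $\mathcal OG$-lattice and those of its reduction.
\item An $\FF_{p^f}G$-module which is isomorphic to all its Galois conjugates is defined over $\FF_p$.
\item For some $a\geq 0$ the function with value $p^a$ on $p$-regular elements and $0$ elsewhere is a difference of characters of projective $\ZZ_pG$-lattices.
\item If $g_p\ne1$ and a $\ZZ_pG$-lattice $X$ is projective over $\langle g_p\rangle$, then $\chi_X(g)=0$.
\item Let $X$ be a $\ZZ_pG$-lattice, $S$ a simple $\FF_pG$-module and $P_S$ its projective cover over $\ZZ_pG$. The multiplicity of $P_S$ in the projective cover of $X$ is the dimension of $\Hom_G(\bar X,S)$ over $\End_G(S)$. The multiplicity of $P_S$ as a direct summand of $X$ is the dimension of the subspace of maps factoring through a projective module. This subspace is the image of $\sum_{g\in G}g$ on $\Hom_{\FF_p}(\bar X,S)$.
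\end{enumerate}
\end{lemma}

The index of a central simple algebra over a number field equals its order in the Brauer group, and the reduced norm of a central simple algebra over a $p$-adic field is surjective \cite[\S\S 32, 33]{Rei75}. We also need strong approximation.

\begin{theorem}[Eichler, Kneser, see {\cite[Theorem 7.12]{PR94}}]\label{approx}
Let $A$ be a finite-dimensional semisimple $\QQ$-algebra, no simple component of which is a totally definite quaternion algebra. Then the elements of reduced norm $1$ in $A$ are dense in the group of finite id\`eles of $A$ of reduced norm $1$.
\end{theorem}

\subsection{Virtually free groups}
Let $\Gamma$ be the fundamental group of a finite graph of finite groups. The vertex groups embed in $\Gamma$, and a normal subgroup meeting them trivially is free.

\begin{theorem}[Zalesskii, Melnikov \cite{ZM88}, see also {\cite[Chapters 6, 7]{Rib17}}]\label{ZM}
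Every finite subgroup of the profinite completion of $\Gamma$ is conjugate to a subgroup of a vertex group.
\end{theorem}

\begin{lemma}\label{free}
Let $\Phi$ be a finitely generated free group and $R$ a normal subgroup of finite index. Then every element of order at most $n$ in the finite group $\Phi/R'R^{n!}$ lies in the abelian subgroup $R/R'R^{n!}$.
\end{lemma}
\begin{proof}
The group $\Phi/R'$ is torsion-free \cite{Hig55}. Suppose $x^j=y^{n!}$ with $x\in\Phi/R'$, $y\in R/R'$ and $1\le j\le n$. Roots in the free abelian group $R/R'$ are unique, so $y^x=y$. Hence $(xy^{-n!/j})^j=1$ and $x=y^{n!/j}$.
\end{proof}

\section{Preparatory results}\label{prep}
In this section and the next one $U$ and $n$ are fixed. An \emph{extension} is a finite group $H$ with an epimorphism $\pi:H\to U$, whose kernel we denote by $N_H$. Modules and characters of $U$ are inflated to $H$ without further notice. We call $H$ \emph{thin} if it satisfies condition (b) of Theorem~\ref{main}.

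\subsection{Locally split extensions}
A \emph{local splitting} of $H$ assigns to every elementary subgroup $E\le U$ a subgroup $\tilde E\le H$, mapped isomorphically onto $E$ by $\pi$, such that
\begin{equation}\label{comp}
\text{if $E^u\le F$, then $\tilde E^h\le\tilde F$ for some $h\in\pi^{-1}(u)$.}
\end{equation}
If $H$ is contained in an extension $G$, compatibly with the maps to $U$, then the same subgroups form a local splitting of $G$.

For $u\in U$ let $\tilde u$ be the preimage of $u$ in the subgroup assigned to $\langle u\rangle$. We call the $N_H$-conjugates of the elements $\tilde u$ \emph{distinguished}. By \eqref{comp} all elements of every $\tilde E$ are distinguished, and so are all $H$-conjugates of distinguished elements. We can therefore define a class function by
$$\theta_H(h)=\begin{cases}|C_{N_H}(h)| & \text{if $h$ is distinguished,}\\ 0&\text{otherwise.}\end{cases}$$
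Its restriction to $N_H$ is the regular character. Every fibre of $\pi$ contains exactly one $N_H$-class of distinguished elements, so every class function $\varphi$ on $H$ satisfies
\begin{equation}\label{average}
\frac1{|H|}\sum_{h\in H}\theta_H(h)\varphi(h)=\frac1{|U|}\sum_{u\in U}\varphi(\tilde u).
\end{equation}

\begin{lemma}\label{theta}
If $E\le U$ is elementary and $\lambda$ is a character of $E\cong\tilde E$, then $\Ind_{\tilde E}^H\lambda=\theta_H\cdot\Ind_E^U\lambda$. Moreover $\theta_H$ is a virtual character, and $\theta_G=\Ind_H^G\theta_H$ for every extension $G$ containing $H$.
\end{lemma}
\begin{proof}
Let $h\in H$ and $u\in U$ with $\pi(h)^u\in E$. The number of $x\in\pi^{-1}(u)$ with $h^x\in\tilde E$ is $\theta_H(h)$, which gives the formula. By Brauer's theorem $1_U=\sum_i a_i\Ind_{E_i}^U\lambda_i$ with $a_i\in\ZZ$ and $E_i$ elementary. So $\theta_H=\sum_i a_i\Ind_{\tilde E_i}^H\lambda_i$, and the same holds for $G$.
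\end{proof}

\begin{proposition}\label{extension}
There is a thin extension $H$ with a local splitting such that $\theta_H\in R_\QQ(H)$ and $N_H$ is perfect.
\end{proposition}
\begin{proof}
We first construct a thin extension with a local splitting and then enlarge it twice.

(a) We use a group of the kind employed in \cite{LS07} to realize fusion systems. Take a copy $\tilde E$ of each elementary subgroup $E\le U$ and form the free product of these copies. For each triple $(E,F,u)$ with $E^u\le F$ adjoin a stable letter which conjugates $\tilde E$ into $\tilde F$ in the way $u$ conjugates $E$ into $F$. The resulting group $\Gamma$ is the fundamental group of a finite graph of groups with vertex groups $\tilde E$. Sending $\tilde E$ to $E$ and the stable letter of $(E,F,u)$ to $u$ defines an epimorphism $\Gamma\to U$. Its kernel $\Phi$ is finitely generated and free.

Let $R$ range over the normal subgroups of finite index of $\Gamma$ contained in $\Phi$. Let $\mathcal B_R$ be the set of subgroups of $\Gamma/R$ of order at most $n$ whose image in $U$ is not elementary. These finite sets form an inverse system. An element of the limit would give a subgroup of order at most $n$ of the profinite completion of $\Gamma$ with non-elementary image in $U$, contradicting Theorem~\ref{ZM}. Hence some $\mathcal B_R$ is empty. By Lemma~\ref{free} the extension $H=\Gamma/R'R^{n!}$ is thin, and the images of the $\tilde E$ form a local splitting.

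(b) Let $H$ be a thin extension and $A$ a finite group acting on a non-empty finite set $\Omega$. Put
$$B=\{(h_\omega)\in H^\Omega:\pi(h_\omega)\text{ does not depend on }\omega\},\qquad H[A]=B\rtimes A.$$
Then $H[A]$ is an extension with kernel $N_H^\Omega\rtimes A$ which contains $H$ diagonally. Suppose that all elements of order at most $n$ of $A$ lie in an abelian subgroup $A_0$ acting trivially on $\Omega$. Then every subgroup of order at most $n$ of $H[A]$ lies in $B\times A_0$. Projecting it to the coordinates we see that $H[A]$ is thin.

(c) We arrange that $\theta_H\in R_\QQ(H)$. Let $\mathcal G$ be the Galois group over $\QQ$ of the field of $|H|$-th roots of unity, $f=|\mathcal G|$ and $k=f^2$. Apply (b) to the cyclic group $A$ of order $k\cdot n!$ acting on $\Omega=\ZZ/k\ZZ$ by shifts. The function $\theta_B$ is the restriction of the outer tensor power $\theta_H^{\otimes k}$ from $H^k$ to $B$, so
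$$\theta_{H[A]}=\Ind_B^{H[A]}\Res_B\theta_H^{\otimes k}.$$
The multiplicities of the irreducible characters in $\theta_H^{\otimes k}$ are constant on the orbits of $\mathcal G\times\ZZ/k\ZZ$. It is therefore enough to show that $\Ind\Res$ maps each orbit sum into $R_\QQ(H[A])$.

Let $\chi\in\Irr(H^k)$ have a stabilizer of order $d$ in $\ZZ/k\ZZ$. Up to the order of the factors, $\chi$ is the $d$-th outer tensor power of some $\chi_0\in\Irr(H^{k/d})$. Both characters have the same field of values, and the Brauer class of $\chi$ is the $d$-th power of that of $\chi_0$. The Schur index of $\chi_0$ divides $f$, so the Schur index $m$ of $\chi$ divides $f/\gcd(f,d)$. On the other hand, the group of shifts sending $\chi$ to a Galois conjugate has order dividing both $df$ and $f^2$. Hence the number of Galois classes in the orbit of $\chi$ is a multiple of $f/\gcd(f,d)$, and thus of $m$. These classes are shifts of each other, so their sums have the same image under $\Ind\Res$. As $m$ times the sum of the Galois conjugates of $\chi$ is afforded by a rational representation, the claim follows. We replace $H$ by $H[A]$.

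(d) Finally we make the kernel perfect. Let $\Omega$ be a non-trivial perfect group of order divisible by $|N_H|$, and write $\Omega=\Phi/R$ for a finitely generated free group $\Phi$. Let $A$ be the last term of the derived series of $\Phi/R'R^{n!}$. It is perfect and acts transitively on $\Omega$ by multiplication. By Lemma~\ref{free} and (b) the extension $H[A]$ is thin. Let $N_1$ be the normal closure of $A$ in $N_H^\Omega\rtimes A$, a perfect group. Modulo $N_1$ the pairwise commuting copies of $N_H$ are all identified. So the quotient is abelian, and a diagonal element $(x,\ldots,x)$ maps to $x^{|\Omega|}=1$. Thus $N_1$ is the derived subgroup of $N_H^\Omega\rtimes A$, is normal in $H[A]$ and contains $N_H$. Now $N_1H$ is a thin extension with kernel $N_1$. By Lemma~\ref{theta} it keeps the property obtained in (c).
\end{proof}

\subsection{Relatively projective lattices}
From now on $H$ is as in Proposition~\ref{extension}. For a prime $p$ fix a Sylow $p$-subgroup $P$ of $U$. We call a $\ZZ_pH$-lattice \emph{good} if it is projective relative to $\tilde P$. Good lattices are projective over $N_H$, so their $N_H$-coinvariants are $\ZZ_pU$-lattices. Their characters span an ideal $\mathcal A$ of $R_{\QQ_p}(H)$. In this subsection we abbreviate $N=N_H$ and $\theta=\theta_H$.

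\begin{lemma}\label{ideal}
We have $\theta\in\mathcal A$.
\end{lemma}
\begin{proof}
Let $Q\le\tilde P$ be cyclic. Apply Lemma~\ref{facts}(3) to $N_H(Q)/Q$, where $N_H(Q)$ is the normalizer of $Q$, then inflate and induce to $H$. We obtain $\eta_Q\in\mathcal A$ which takes a value $p^{a_Q}$ on all $h$ such that $\langle h_p\rangle$ is conjugate to $Q$. The $p$-part of a distinguished element is conjugate to an element of $\tilde P$, so $\theta\cdot\prod_Q(p^{a_Q}-\eta_Q)=0$. Since $\theta\in R_{\QQ_p}(H)$, this shows that $p^a\theta\in\mathcal A$ for some $a$.

It remains to find an integer $m$ prime to $p$ with $m\theta\in\mathcal A$. We argue as in the usual proofs of induction theorems. It suffices to find for every $u\in U$ some $\psi_u\in R_{\QQ_p}(U)$ such that $\theta\psi_u\in\mathcal A$ and $\psi_u(u)$ is an integer prime to $p$. Indeed, $\prod_u(\psi_u(u)-\psi_u)=0$, and so we can take $m=\prod_u\psi_u(u)$.

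Let $C$ be generated by the $p'$-part of $u$, let $T$ be a Sylow $p$-subgroup of $N_U(C)$ and put $E=C\times C_T(C)$. Let $c$ be the product of the primes dividing $|C|$ and $\Lambda$ the set of linear characters of $E$ of order $c$. An automorphism of $C$ fixing a character of order $c$ is trivial modulo the Frattini subgroup, and hence has order prime to $p$. So $T/C_T(C)$ acts freely on $\Lambda$. Choose representatives $\Lambda_0$ of the orbits and put
$$\psi'=\sum_{\lambda\in\Lambda_0}\Ind_E^{CT}\lambda,\qquad\psi_u=\Ind_{CT}^U\psi'.$$
On $E$ we have $\psi'=\sum_{\lambda\in\Lambda}\lambda$. On elements whose $p'$-part generates $C$ this is the sum of the primitive $c$-th roots of unity, which is $\pm1$. If $u^x\in CT$, then $x\in N_U(C)$ and $u^x\in E$. Hence $\psi_u(u)$ is, up to sign, the number of fixed points of $u_p$ on $N_U(C)/CT$, and this is prime to $p$.

Let $\mathcal O$ be obtained from $\ZZ_p$ by adjoining the $c$-th roots of unity. By Lemma~\ref{theta}, $\theta\psi_u$ is the character of the $\mathcal OH$-lattice $Y=\bigoplus_{\lambda\in\Lambda_0}\Ind_{\tilde E}^H\lambda$. It is a direct summand of $\mathcal O[H/Q]$, where $Q$ is the Sylow $p$-subgroup of $\tilde E$, and $Q$ is conjugate to a subgroup of $\tilde P$. By \eqref{comp} every element of $T$ has a preimage normalizing $\tilde E$. So the isomorphism type of $\Ind_{\tilde E}^H\lambda$ depends only on the $T$-orbit of $\lambda$, and $Y$ is isomorphic to all its Galois conjugates. By Lemma~\ref{facts}(2) the module $\bar Y$ is obtained by extending scalars from an $\FF_pH$-module, which is then a direct summand of a multiple of $\FF_p[H/Q]$. By Lemma~\ref{facts}(1) we get $Y\cong\mathcal O\otimes Y_0$ for a good lattice $Y_0$. Thus $\theta\psi_u\in\mathcal A$. By \eqref{average} the character of $(Y_0)_N$ is $\psi_u$, so $\psi_u\in R_{\QQ_p}(U)$.
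\end{proof}

\begin{lemma}\label{full}
If $Y$ and $Y'$ are good, then every $\ZZ_pU$-homomorphism $Y_N\to Y'_N$ is induced by a $\ZZ_pH$-homomorphism $Y\to Y'$.
\end{lemma}
\begin{proof}
As $Y$ is projective relative to $\tilde P$, it is enough to show that $Y'\to Y'_N$ splits over $\tilde P$. We may assume $Y'=\Ind_{\tilde P}^HZ$, so that $Y'_N=\Ind_P^UZ$. Let $u\in U$ and $D=P\cap uPu^{-1}$. By \eqref{comp} there are $a\in N$ and $b\in\pi^{-1}(u)$ with $\tilde D^a\le\tilde P$ and $\tilde D^b\le\tilde P$. For $h=a^{-1}b$ we get $\tilde D^a\le\tilde P\cap h\tilde Ph^{-1}$, so $\pi$ maps $\tilde Ph\tilde P$ bijectively onto $PuP$. Choose one such $h$ for every double coset $PuP$. The sum of the corresponding summands in the Mackey decomposition of $\Res_{\tilde P}Y'$ maps isomorphically onto $Y'_N$.
\end{proof}

\begin{proposition}\label{virtual}
There is an integer $b$ such that for every prime $p$ there are good lattices $Y_+$ and $Y_-$ of rank at most $b$ with
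$$\chi_{Y_+}-\chi_{Y_-}=\theta,\qquad (Y_+)_N\cong\ZZ_p,\qquad (Y_-)_N=0.$$
\end{proposition}
\begin{proof}
Write $\theta$ as the difference of the characters of two $\QQ H$-modules without common constituents. By \eqref{average} the only constituent of $\theta$ which is trivial on $N$ is $1_H$, with multiplicity one. So for all $p$ not dividing $|H|$ we can use lattices in these two modules. Only finitely many primes remain, and for them we need not control the ranks.

The trivial lattice is a direct summand of $\ZZ_p[U/P]=\ZZ_p[H/\tilde P]_N$. Lift the corresponding idempotent to an endomorphism by Lemma~\ref{full} and apply Fitting's lemma. This gives a good lattice $I$ with $I_N\cong\ZZ_p$.

Let $\mathcal A_0$ be the span of the characters of the good lattices with zero coinvariants. If $Y$ is good, then $Y'=I\otimes Y_N$ is good and $Y'_N\cong Y_N$. By Lemma~\ref{full} there are maps $\alpha:Y\to Y'$ and $\beta:Y'\to Y$ inducing mutually inverse isomorphisms of the coinvariants. Consider the Fitting decompositions for $\beta\alpha$ and $\alpha\beta$. The summands on which these maps are invertible are isomorphic via $\alpha$. The summands on which they are topologically nilpotent have zero coinvariants. Hence $\chi_Y\equiv\chi_I\,\chi_{Y_N}$ modulo $\mathcal A_0$.

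By Lemma~\ref{ideal} we have $\theta=\chi_{Y_1}-\chi_{Y_2}$ for good lattices $Y_1$ and $Y_2$. By \eqref{average} the characters of their coinvariants differ by $1_U$. So $\theta\equiv\chi_I$ modulo $\mathcal A_0$, which is the assertion.
\end{proof}

\subsection{Almost free modules}\label{bigG}
Let $r>\max(n,|H|,2)$ be a prime. Let $M$ be the additive group of $\FF_rU$ and $L=M\rtimes U$, where $U$ acts by left multiplication. Then $L$ acts on the set $M$ by affine maps. Inside the wreath product $H^M\rtimes L$ define
$$G=\{(h_x)_{x\in M}\,\ell\ :\ \pi(h_x)\text{ is the image of $\ell$ in $U$ for all }x\in M\}.$$
The subgroup $K=N_H^M$ is normal in $G$ and $G/K=L$. So $G$ is an extension with kernel $N_G=K\rtimes M$. It contains $H$ via $h\mapsto(h,\ldots,h)\pi(h)$.

The extension $G$ is thin. Indeed, let $J\le G$ have order at most $n$. By the Schur--Zassenhaus theorem we may assume that the image of $J$ in $L$ lies in $U$, the stabilizer of $0\in M$. Projection to the coordinate $0$ is then a homomorphism $J\to H$, so $\pi(J)$ is elementary. Moreover $J\cap N_G$ lies in $K$, and all its projections to $N_H$ are abelian.

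Put $\delta=|U|\,(r^{-1}+2^{1-r/|U|})$ and note that $\delta$ tends to $0$ as $r$ grows.

\begin{lemma}\label{almostfree}
Let $k$ be an algebraically closed field of any characteristic and $S$ a simple $kG$-module on which $K$ acts non-trivially. Then $\dim S\ge r$. If $W\le H$ and $W\cap N_H=1$, then $\Res_WS$ has a free direct summand of codimension at most $\delta\dim S$.
\end{lemma}
\begin{proof}
By Clifford's theorem $\Res_KS=\bigoplus_\sigma S_\sigma$, where $\sigma$ runs over an $L$-orbit of non-trivial simple $kK$-modules and the homogeneous components $S_\sigma$ all have the same dimension. Write $\sigma=\bigotimes_{x\in M}\sigma_x$ and let $Z_\sigma\neq\emptyset$ be the set of $x$ for which $\sigma_x$ is not trivial. As $N_H$ is perfect, $\dim\sigma_x\ge2$ for $x\in Z_\sigma$. Either the $M$-orbit of $\sigma$ has at least $r$ elements, or $Z_\sigma=M$. In both cases $\dim S\ge r$.

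Identify $W$ with a subgroup of $U$. For $1\ne w\in W$ we have $M=C_M(w)\oplus[M,w]$ and $[M,w]\ne0$. Call $\sigma$ \emph{bad} if it is fixed by some $w\ne1$ but not by $[M,w]$. Suppose this is the case, and let $M_\sigma$ be the stabilizer of $\sigma$ in $M$. Then $w$ fixes the translate of $\sigma$ by $m\in M$ if and only if $(w-1)m\in M_\sigma$, and this condition defines a proper subgroup of $M$. So in each $M$-orbit the proportion of bad elements is at most $|U|/r$. The set of bad elements is $W$-invariant, and $\Res_WS$ is a direct sum of modules $\Ind_T^WS_\sigma$, one for each $W$-orbit, where $T$ is the stabilizer of $\sigma$ in $W$. It thus suffices to show that, if $\sigma$ is not bad, $\Res_TS_\sigma$ has a free summand of codimension at most $|U|\,2^{1-r/|U|}\dim S_\sigma$.

We may assume $T\ne1$. For $1\ne w\in T$ the set $Z_\sigma$ is a union of cosets of $[M,w]$, and $w$ fixes only one point in each coset. So $|Z_\sigma|\ge r$ and $w$ fixes at most $|Z_\sigma|/r$ points of $Z_\sigma$. Hence $T$ has at least $r/|U|-1$ regular orbits on $Z_\sigma$. Let $Z$ be a set of representatives of these orbits, $K_0=N_H^Z\le K$ and $\tau=\bigotimes_{x\in Z}\sigma_x$. Then $\dim\tau\ge2^{r/|U|-1}$.

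The group $\langle K_0,T\rangle$ is the regular wreath product $K_0\wr T$. As $T$ fixes $\sigma$, the restriction of $S_\sigma$ to the base group $B$ is a multiple of the simple module $\tau^{\otimes T}$. This module extends to a module $\hat\tau$ of $K_0\wr T$ on which $T$ permutes the tensor factors, and therefore
$$S_\sigma\cong\hat\tau\otimes\Hom_B(\hat\tau,S_\sigma)$$
as modules of $K_0\wr T$. Now $\Res_T\hat\tau$ is the permutation module on the set of maps from $T$ to a basis of $\tau$. The proportion of such maps with non-trivial stabilizer is at most $|U|/\dim\tau$. The other maps span a free summand, and its tensor product with any $kT$-module is free.
\end{proof}

In particular, if $\varphi$ is the ordinary or Brauer character of $S$, then
\begin{equation}\label{small}
|\varphi(\tilde u)|\le\delta\,\varphi(1)\quad\text{for all $u\ne1$ for which $\varphi(\tilde u)$ is defined.}
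\end{equation}

\section{Proof of the main result}\label{proofs}
We keep the notation of Section~\ref{bigG}. The number $b$ from Proposition~\ref{virtual} does not depend on $r$, so we can fix $r$ such that
\begin{equation}\label{choice}
\delta\,(1+3b|H|)<1/|U|.
\end{equation}
We first show that $\theta_G$ is afforded by a suitable lattice at each prime.

\begin{proposition}\label{local}
For every prime $p$ there is a $\ZZ_pG$-lattice $X$ with character $\theta_G$ which is free of rank one over $\ZZ_pN_G$ and satisfies $X_K\cong\ZZ_p[L/U]$.
\end{proposition}
\begin{proof}
Take $Y_\pm$ from Proposition~\ref{virtual} and put $X_\pm=\Ind_H^GY_\pm$. These lattices are projective over $N_G$, and $\chi_{X_+}-\chi_{X_-}=\theta_G$ by Lemma~\ref{theta}. As $(X_\pm)_K=\Ind_U^L(Y_\pm)_{N_H}$, we have $(X_+)_K\cong\ZZ_p[L/U]$ and $(X_-)_K=0$. Let $Q$ be the projective cover of $X_-$. Then $K$ acts non-trivially on every simple quotient of $Q$, so $Q_K=0$. We claim that $Q$ is isomorphic to a direct summand of $X_+$.

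Let $S$ be a simple $\FF_pG$-module on which $K$ acts non-trivially, with Brauer character $\varphi$. Let $k$ be an algebraic closure of $\FF_p$ and consider the $kH$-modules $V_\pm=k\otimes\Hom_{\FF_p}(\bar Y_\pm,S)$. Let $d_+$ be the rank of $\sum_{h\in H}h$ on $V_+$ and let $d_-$ be the dimension of the space of $H$-fixed points of $V_-$. By Lemma~\ref{facts}(5) and Frobenius reciprocity we have to show that $d_+\ge d_-$.

Lemma~\ref{almostfree} applies to each simple summand of $k\otimes S$. So $\Res_{\tilde P}V_\pm$ has a free summand of codimension at most $b\delta\varphi(1)$. As $V_\pm$ is a direct summand of $\Ind_{\tilde P}^H\Res_{\tilde P}V_\pm$, it has a projective summand $\Pi_\pm$ of codimension at most $\epsilon=b|H|\delta\varphi(1)$. Hence
$$d_+\ge\dim\Pi_+^H,\qquad d_-\le\dim\Pi_-^H+\epsilon.$$
The dimension of $\Pi_\pm^H$ is the sum of the values of the Brauer character of $\Pi_\pm$, divided by $|H|$. If we use the Brauer character of $V_\pm$ instead, this number changes by at most $\epsilon$. With sums running over $p$-regular elements, \eqref{average}, \eqref{small} and \eqref{choice} give
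$$d_+-d_-\ge\frac1{|H|}\sum_h\theta_H(h)\varphi(h)-3\epsilon=\frac1{|U|}\sum_u\varphi(\tilde u)-3\epsilon\ge\Big(\frac1{|U|}-\delta-3b|H|\delta\Big)\varphi(1)>0.$$

So $X_+\cong X'\oplus Q$. Let $X''$ be the kernel of $Q\to X_-$ and put $X=X'\oplus X''$. Then $\chi_X=\chi_{X_+}-\chi_{X_-}=\theta_G$. The map $Q\to X_-$ splits over $N_G$, so $X''$ is projective over $N_G$ and $X''_K=0$. Hence $X_K\cong\ZZ_p[L/U]$. Finally $\Res_{N_G}X$ is projective and affords the regular character, so it is free of rank one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have seen that $G$ is thin, which is (b). By Proposition~\ref{local}, $\theta_G$ is a proper character. It lies in $R_\QQ(G)$, so it is afforded by a $\QQ G$-module $V$. Let $G\times U$ act on $V\otimes\QQ U$ by
$$(g,u)\cdot(v\otimes y)=gv\otimes\pi(g)yu^{-1}.$$
The restriction of this module to $G$ is $\Ind_{N_G}^G\Res_{N_G}V\cong\QQ G$. So $V\otimes\QQ U\cong\QQ G_s$ for a homomorphism $s:U\to(\QQ G)^\times$. In the same way the lattice $X$ of Proposition~\ref{local} gives $X\otimes\ZZ_pU\cong\ZZ_pG_{s_p}$ for some $s_p:U\to(\ZZ_pG)^\times$.

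The $K$-coinvariants of $X\otimes\ZZ_pU$ are $\ZZ_p[L/U]\otimes\ZZ_pU$. This is isomorphic to $\ZZ_pL_\iota$, where $\iota:U\to L$ is the inclusion. As units lift from $\ZZ_pL$ to $\ZZ_pG$, we may assume after conjugation that $s_p$ induces $\iota$ modulo $K$. Likewise we may assume this for $s$. Write $\QQ G=\QQ L\times A$, where $A$ is the product of the simple components on which $K$ acts non-trivially, and put $A_p=\QQ_p\otimes A$. Since the modules belonging to $s$ and $s_p$ have the same character, there is $\alpha_p\in\{1\}\times A_p^\times$ with
\begin{equation}\label{integral}
\alpha_p\,s(U)\,\alpha_p^{-1}\subseteq\ZZ_pG.
\end{equation}
For almost all $p$ we have $s(U)\subseteq\ZZ_pG$, and for these we take $\alpha_p=1$.

Following \cite{EM18} we now use the centralizer of $s(U)$ to correct the reduced norms. Consider the idempotent $e=|U|^{-1}\sum_us(u)$. The module $\QQ Ge$ consists of the $U$-fixed points of $\QQ G_s$, so it is isomorphic to $V$. By \eqref{average}, \eqref{small} and \eqref{choice} every $\chi\in\Irr(G)$ which is non-trivial on $K$ is a constituent of $\theta_G$. So $e$ has a non-zero image in every simple component of $A_p$. Each element of $eA_pe$ commutes with $s(U)$, because $s(u)e=e=es(u)$, and the reduced norm of $eA_pe$ is surjective. Extending units of $eA_pe$ by the identity, we see that every unit of the centre of $A_p$ is the reduced norm of an element of $\{1\}\times A_p^\times$ centralizing $s(U)$. Multiplying $\alpha_p$ on the right by such an element preserves \eqref{integral}. So we may assume that all $\alpha_p$ have reduced norm $1$.

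By Lemma~\ref{almostfree} the simple components of $A$ have degree at least $r>2$, so Theorem~\ref{approx} applies. It provides $a\in\{1\}\times A^\times$ such that $a\alpha_p^{-1}\in(\ZZ_pG)^\times$ for all $p$. By \eqref{integral} the group $a\,s(U)\,a^{-1}$ lies in $\ZZ_pG$ for all $p$, and hence in $\ZZ G$. Replace $s$ by $asa^{-1}$. It still induces $\iota$ modulo $K$, so its linear extension $\ZZ U\to\ZZ G$ is right inverse to $\ZZ G\to\ZZ U$. This proves (a).

The character of $V\otimes\QQ U$ vanishes at $(g,u)$ unless $g$ is conjugate to $\tilde u$. In that case its value is $|C_{N_G}(\tilde u)|\,|C_U(u)|$, which equals $|C_G(\tilde u)|$ by \eqref{comp}. For elementary $E\le U$ it follows from \eqref{double} that the restriction of $s$ to $E$ and the isomorphism $E\to\tilde E$ define isomorphic $\QQ[G\times E]$-modules. This proves (c).
\end{proof}

\section{Groups with abelian Sylow subgroups}\label{abelian}
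This section is devoted to Theorem~\ref{sylow} and does not use the notation of the previous two. For a lattice $X$ let $\sEnd(X)$ be the ring of endomorphisms modulo those factoring through a projective lattice. It is the degree $0$ part of the Tate $\operatorname{Ext}$-ring of $X$, and it is finite. The first lemma is a version of Carlson's theorem \cite{Car84} for lattices, for which we give a direct proof.

\begin{lemma}\label{split}
Let $J$ be a finite group with an abelian Sylow $p$-subgroup $P$, let $z\in J$ have order $p$ and let $C=\langle c\rangle$ be a group of order $p$. Let $X$ be a $\ZZ_p[J\times C]$-lattice which is projective over $J$. Then $X=X_z\oplus X'$ such that
\begin{enumerate}
\item the projection onto $X_z$ is central in $\sEnd(X)$,
\item for $y\in J$ the value $\chi_{X_z}(y,c)$ equals $\chi_X(y,c)$ if $y_p$ is conjugate to $z$, and $0$ otherwise.
\end{enumerate}
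\end{lemma}
\begin{proof}
Let $x\in H^2(C,\ZZ_p)$ be the generator given by $0\to\ZZ_p\to\ZZ_pC\to\ZZ_pC\to\ZZ_p\to0$. Let $\xi\in H^{2d}(J,\ZZ_p)$ with $d>0$ and let $y\in J$ with $y^p=1$. The pullback of $\xi$ along $c\mapsto y$ is $\xi(y)x^d$ for an integer $\xi(y)$, unique modulo $p$, which depends only on the class of $y$.

If such a $y$ is not conjugate to $z$, then $\xi_y(y)\not\equiv\xi_y(z)$ for some $\xi_y$. To see this assume $y,z\in\Omega_1(P)$. The elements of $H^2(P,\ZZ_p)\cong\Hom(P,\QQ/\ZZ)$ give all linear forms on the $\FF_p$-space $\Omega_1(P)$. So some polynomial in these classes, without constant term, gives the characteristic function of $z$. The sum of its conjugates under the $p'$-group $N_J(P)/C_J(P)$ vanishes at $y$ but not at $z$. Hence one of its homogeneous components separates $y$ from $z$. By Swan's theorem \cite{Swa60} every $N_J(P)$-invariant class is restricted from $J$, as $P$ is abelian.

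After tensoring the sequence defining $x$ with $X$ the two middle terms are projective over $J\times C$. So $x$ is invertible in the Tate $\operatorname{Ext}$-ring of $X$, and each $\xi$ as above gives a central element $t_\xi=\xi x^{-d}$ of $\sEnd(X)$. For $y^p=1$ its restriction to $D_y=\langle(y,c)\rangle$ is the scalar $\xi(y)$. Let
$$t=\prod_y\,(t_{\xi_y}-\xi_y(y)),$$
where $y$ runs over the elements with $y^p=1$ which are not conjugate to $z$. Some positive power of $t$ is a central idempotent. It restricts to the identity on $D_z$, and to zero on $D_y$ for each $y$ in the product. Lift it to an idempotent endomorphism of $X$, with image $X_z$ and kernel $X'$. Then $X'$ is projective over $D_z$ and $X_z$ is projective over these $D_y$. If $y$ is a $p$-element of order greater than $p$, then the subgroup of order $p$ of $\langle(y,c)\rangle$ lies in $J$, so $X$ itself is projective over $\langle(y,c)\rangle$. Now (2) follows from Lemma~\ref{facts}(4).
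\end{proof}

From now on $G$ is a finite group with an abelian Sylow $p$-subgroup $P$.

\begin{lemma}\label{orderp}
If $v\in\V(\ZZ G)$ has order $p$, then there is $z\in P$ of order $p$ such that $\varepsilon_z(v)=1$ and all other partial augmentations of $v$ vanish.
\end{lemma}
\begin{proof}
Let $z\in G$ have order $p$ and apply Lemma~\ref{split} to the $\ZZ_p[G\times\langle v\rangle]$-lattice $X=\ZZ_pG$. By \eqref{double} and Lemma~\ref{pa}(1) the trace of $v$ on the $G$-coinvariants of $X_z$ is
$$\frac1{|G|}\sum_{g\in G}\chi_{X_z}(g,v)=\varepsilon_z(v).$$
These coinvariants are a direct summand of the trivial lattice $X_G=\ZZ_p$. So $\varepsilon_z(v)\in\{0,1\}$, and the partial augmentations add up to $1$.
\end{proof}

\begin{proposition}\label{commutator}
Let $U\le\V(\ZZ G)$ and let $v$ be a central element of $U$ of order $p$. Then $v\notin U'$.
\end{proposition}
\begin{proof}
Let $z$ be as in Lemma~\ref{orderp}. We view $X=\ZZ_pG$ as a lattice over the commutative ring $\Lambda=\ZZ_p[P\times\langle v\rangle]$ and apply Lemma~\ref{split} with $J=P$. Put $d=(z,v)$, so that $P\times\langle v\rangle=P\times\langle d\rangle$. The character of $X_z$ is rational valued, being that of a $\QQ_p$-representation of a $p$-group. Using that $X_z$ is free over $P$, we see that it vanishes outside $\langle d\rangle$ and has the value $|C_G(z)|$ on the generators of $\langle d\rangle$. So all linear characters which are trivial on $d$ have the same multiplicity $k_0$ in $X_z$, all others have the same multiplicity $k_1$, and
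\begin{equation}\label{mult}
k_0-k_1=|C_G(z):P|\not\equiv0\bmod p.
\end{equation}

Let $\mathcal O$ be obtained from $\ZZ_p$ by adjoining the $|P|$-th roots of unity, let $\mathfrak m$ be its maximal ideal and $\zeta$ a primitive $p$-th root of unity. Choose linear characters $\alpha$ and $\lambda$ of $P\times\langle d\rangle$ such that $\alpha$ is trivial on $P$, $\lambda(d)=1$ and $\alpha(d)=\lambda(z)=\zeta$. For a $\Lambda$-automorphism $f$ of $X_z$ and a linear character $\beta$ let $\det_\beta(f)$ be the determinant of $f$ on the $\beta$-eigenspace of $X_z$ over the quotient field of $\mathcal O$. Then
$$\rho(f)=\frac{\det_1(f)\,\det_{\alpha\lambda}(f)}{\det_\alpha(f)\,\det_\lambda(f)}$$
defines a homomorphism to $\mathcal O^\times$.

Suppose $f=1+f_1f_2$ with $f_2:X_z\to\Lambda^m$ and $f_1:\Lambda^m\to X_z$. On each eigenspace $\det(1+f_1f_2)=\det(1+f_2f_1)$. Hence $\det_\beta(f)=\beta(\Delta)$ for all $\beta$, where $\Delta\in\Lambda$ is the determinant of the matrix $1+f_2f_1$. Write $\Delta=a_0+(d-1)a_1$ with $a_0\in\ZZ_pP$ and $a_1\in\Lambda$, and let $\varepsilon$ be the augmentation. Then
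$$\varepsilon(\Delta)\,(\alpha\lambda)(\Delta)-\alpha(\Delta)\,\lambda(\Delta)=(\zeta-1)\big(\varepsilon(a_0)\,(\alpha\lambda)(a_1)-\lambda(a_0)\,\alpha(a_1)\big).$$
This lies in $(\zeta-1)\mathfrak m$, because all linear characters agree modulo $\mathfrak m$. So $\rho(f)\in1+(\zeta-1)\mathfrak m$. Every unit of $\sEnd(X_z)$ comes from an automorphism, and therefore $\rho$ induces a homomorphism
$$\sEnd(X_z)^\times\longrightarrow\mathcal O^\times/(1+(\zeta-1)\mathfrak m).$$

As $v$ is central in $U$, right multiplication by $u^{-1}$, for $u\in U$, defines an action of $U$ on $X$ by $\Lambda$-automorphisms. By Lemma~\ref{split}(1) the ring $\sEnd(X_z)$ is a direct factor of $\sEnd(X)$. We thus obtain a homomorphism from $U$ to the abelian group $\mathcal O^\times/(1+(\zeta-1)\mathfrak m)$. The element $v$ acts as $z^{-1}d\in\Lambda$, so it acts on the eigenspaces of $1$, $\alpha\lambda$, $\alpha$ and $\lambda$ as $1$, $1$, $\zeta$ and $\zeta^{-1}$. Its image is therefore the class of $\zeta^{k_0-k_1}$, which is not trivial by \eqref{mult}.
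\end{proof}

\begin{proof}[Proof of Theorem~\ref{sylow}]
Let $U\le\V(\ZZ G)$ be a finite $p$-group. If $U'\ne1$, then $U'$ contains a central element of $U$ of order $p$. So $U$ is abelian by Proposition~\ref{commutator}. It therefore embeds in $P$ if for every power $q=p^i$, $i\geq 0$, the order of $E=\Omega_1(U^q)$ is at most the order of $\Omega=\Omega_1(P^q)$.

Let $W=N_G(P)/C_G(P)$. Extend each linear character of $\Omega$ to $P$, add these extensions, and sum the result over its $W$-conjugates. We get a $W$-invariant character $\psi$ of $P$ whose restriction to $\Omega$ is $|W|$ times the regular character. By Burnside's theorem elements of $P$ which are conjugate in $G$ are conjugate under $W$. So we can define $\Psi(g)=\psi(y)$, where $y\in P$ is conjugate to $g_p$, and $\Psi$ is a virtual character of $G$ by Brauer's characterization.

Let $1\ne v\in E$ and take $z$ from Lemma~\ref{orderp}. By Lemma~\ref{pa}(2), $z$ is the $q$-th power of an element of $G$, and hence of a $p$-element. So $z$ is conjugate to a non-trivial element of $\Omega$, and the linear extension of $\Psi$ satisfies $\Psi(v)=\Psi(z)=0$. Thus $\Psi$ gives a virtual character of $E$ vanishing outside the identity. It follows that $|E|$ divides $\Psi(1)=|W|\,|\Omega|$, and $|W|$ is prime to $p$.
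\end{proof}

\section{Applications}\label{appl}

\subsection{The Subgroup Isomorphism Problem}
Both corollaries follow from Theorem~\ref{main} with $n=|U|$.

\begin{proof}[Proof of Corollary~\ref{SIP}]
The group $U$ embeds in $\V(\ZZ G)$. If it also embeds in $G$, then by (b) it has an abelian normal subgroup with elementary, hence nilpotent, quotient. The quotients of $S_4$ and $\SL(2,3)$ by their largest abelian normal subgroups are $S_3$ and $A_4$, which are not nilpotent. For the last claim let $U$ be the direct product of extraspecial groups of orders $2^5$ and $3^5$. In the quotient of $U$ by any abelian normal subgroup neither Sylow subgroup is cyclic, so this quotient is not elementary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nonsplit}]
By (a) the map $\ZZ G\to\ZZ U$ splits. A complement of $\ker\pi$ in $G$ would be a subgroup of order $n$ with non-elementary image, which (b) excludes.
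\end{proof}

\begin{remark}
Theorem~\ref{main} leaves (SIP) undecided for groups having an abelian normal subgroup with elementary quotient. These include the cyclic groups, the $p$-groups, $S_3$ and $A_4$. The groups $G$ in our counterexamples are very large and never solvable, since $N_H$ is a non-trivial perfect group. We do not know whether $G$ can be chosen solvable when $U$ is solvable.
\end{remark}

\subsection{Projective special linear groups}
\begin{proof}[Proof of Corollary~\ref{psl}]
The Sylow subgroups of $\PSL(2,q)$ are abelian, except possibly the Sylow $2$-subgroups for odd $q$, which are dihedral. The abelian case is Theorem~\ref{sylow}. If the Sylow $2$-subgroups of $G$ are dihedral, then every finite $2$-subgroup of $\V(\ZZ G)$ is isomorphic to a subgroup of $G$ by \cite[Theorem 2]{Mar17}.
\end{proof}

\end{document}
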